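\documentclass{amsart}
\usepackage[left=1in,right=1in,top=1.2in,bottom=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[noabbrev,capitalize,nameinlink]{cleveref}

\title[Counting matchings in arbitrary graphs]{Deterministic counting of matchings in arbitrary graphs in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\haf}{\operatorname{haf}}
\newcommand{\poly}{\operatorname{poly}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

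\begin{document}

\begin{abstract}
Let $G$ be an $n$-vertex graph with no restriction on its degrees. We give a deterministic algorithm that approximates the number of matchings of $G$ to relative error $\eps$ in time $n^{O(\log^2(n/\eps))}$. This derandomizes the 1989 theorem of Jerrum and Sinclair in quasi-polynomial time; the best deterministic running time known to us was $\exp(O(\sqrt n\log^2 n))$. The algorithm evaluates the monomer-dimer partition function at every complex activity off the negative real axis, and on that axis the problem is known to be $\#$P-hard. It also counts matchings of any given size up to $1/2-\delta$ times the matching number, and it approximates permanents and hafnians whose entries lie in $[n^{-1/2},1]$. For entries in $[n^{-1/2+c},1]$ and inverse polynomial error, the running time is polynomial.

The proof rests on an exact equation: the monomer probabilities of any graph solve the mean-field equation, once each monomer weight is shifted by one directional derivative of the solution. Zero-freeness bounds this shift independently of the degrees. Iterating the equation gives accuracy $e^{-\Omega(s^2)}$ at monomer weight $s$, which is enough to survive analytic continuation to $s=1$.
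\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of approximate counting was developed for three related problems: evaluating the permanent, counting all matchings of a graph, and counting its matchings of a given size, that is, the independent sets of a given size in its line graph. All three are $\#$P-hard \cite{Val79a,Val79b}. Jerrum and Sinclair \cite{JS89} found a fully polynomial randomized approximation scheme for the number of matchings of an arbitrary graph, and their method later led to one for the permanent \cite{JSV04}. It has been a basic open question since then whether these algorithms need their random bits.

Given a simple graph $G$, let $m_k(G)$ be the number of its matchings of size $k$, and let $m^*(G)$ be the size of a largest matching. The monomer-dimer partition function at activity $\lambda$ is
\[Z_G(\lambda)=\sum_{k\ge0}m_k(G)\lambda^k,\]
so $Z_G(1)$ counts all matchings. We also allow edge weights in $[0,1]$, in which case each matching is counted with the product of its edge weights.

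Bayati, Gamarnik, Katz, Nair and Tetali \cite{BGKNT07} used correlation decay to obtain a deterministic fully polynomial scheme (an FPTAS) for $Z_G(\lambda)$, $\lambda>0$, on graphs of bounded maximum degree $\Delta$. The exponent of their running time grows like $\sqrt\Delta\log\Delta$, which for general graphs gives time $\exp(O(\sqrt n\log^2n))$. The interpolation method \cite{Bar16,PR17} extends the bounded-degree result to complex $\lambda$, again with $\sqrt\Delta$ in the exponent. The degree bound can be relaxed to a bound on the connective constant \cite{SSSY17,BGGS21}, but this does not help for dense graphs. Very recently, Yin and Zhang \cite{YZ26} gave FPTASes without a degree bound for the hard-core model and for more general spin systems at high temperature. A high-temperature condition limits the total interaction at each site, which for matchings amounts to $\lambda=O(1/\Delta)$.

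The situation for sets of a given size is similar. On bounded-degree graphs, Davies and Perkins \cite{DP23} located the computational threshold for independent sets, and Jain, Michelen, Pham and Vuong \cite{JMPV23} proved that the down-up walk mixes in optimal time below it. Jain, Perkins, Sah and Sawhney \cite{JPSS22} gave FPTASes in the same range, and for matchings of size at most $(1-\delta)m^*(G)$. Randomized algorithms for matchings need no degree bound \cite{JS89,JM24,MY26}, but the deterministic ones do.

Our main result removes the degree bound at a quasi-polynomial cost. We call $\widehat Z$ an \emph{$\eps$-approximation} of $Z\neq0$ if $\widehat Z=Ze^{\xi}$ for some $\xi\in\C$ with $|\xi|\le\eps$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given a graph $G$ on $n$ vertices with edge weights in $[0,1]$, an activity $\lambda\in\C\setminus(-\infty,0]$ and $\eps\in(0,1/2)$, computes an $\eps$-approximation of $Z_G(\lambda)$ in time
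\[n^{O(\kappa(\lambda)\log^2(n/\eps))},\qquad\text{where}\quad \kappa(\lambda)=\frac{1+|\lambda|}{\cos^2(\frac12\arg\lambda)}\]
and $\arg\lambda\in(-\pi,\pi)$. In particular, the number of matchings of any graph can be $\eps$-approximated deterministically in time $n^{O(\log^2(n/\eps))}$.
\end{theorem}

The range of $\lambda$ is best possible. Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} \cite{BGGS21} showed that approximating $|Z_G(\lambda)|$ is $\#$P-hard on graphs of maximum degree $\Delta\ge3$ for every rational $\lambda<-1/(4(\Delta-1))$. On general graphs it is therefore $\#$P-hard for every rational $\lambda<0$. For non-real $\lambda$ we know of no earlier algorithm, even a randomized one, that runs in time $\exp(n^{o(1)})$ on all graphs. We stress that \cref{thm:main} does not give an FPTAS: we do not know how to make its running time polynomial.

The complex activities are what allow us to count matchings of a given size.

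\begin{theorem}\label{thm:size}
There is a deterministic algorithm which, given $\delta,\eps\in(0,1/2)$, an unweighted graph $G$ on $n$ vertices and an integer $1\le k\le(1/2-\delta)m^*(G)$, computes an $\eps$-approximation of $m_k(G)$ in time $n^{O(\delta^{-1}\log^2(n/\eps))}$.
\end{theorem}

The constant $1/2$ marks a real change in the problem. We show in \cref{prop:threshold} that the range $k\le(1/2+\delta)m^*(G)$ already contains the problem of counting perfect matchings in every graph to which the algorithm of \cite{JS89} applies.

Our last result concerns permanents and hafnians. Barvinok \cite{Bar17} approximated both in quasi-polynomial time when the entries lie in $[\delta,1]$ for a constant $\delta>0$. We can take $\delta$ as small as $n^{-1/2}$.

\begin{theorem}\label{thm:perm}
Let $B$ be an $n\times n$ matrix with entries in $[\delta,1]$, or a symmetric $2n\times2n$ matrix with off-diagonal entries in $[\delta,1]$, where $\delta>0$. For $\eps\in(0,1/2)$, an $\eps$-approximation of $\per B$, respectively $\haf B$, can be computed deterministically in time
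\[n^{O\left((1+1/(\delta^2n))\log^2(n/\eps)\right)}.\]
If moreover $\delta\ge n^{-1/2+c}$ and $\eps\ge\exp(-n^{c/2})$ for a fixed $c\in(0,1/2]$, then time $(n/\eps)^{O(1/c)}$ suffices.
\end{theorem}

\subsection{Overview of techniques}
Give each unmatched vertex $v$ a weight $z_v$, and let $P_G(z)$ be the resulting partition function. Taking every $z_v$ equal to $s$ corresponds to activity $s^{-2}$. The zeros of $s\mapsto P_G(s\one)$ lie on the imaginary axis and can have modulus of order $\sqrt\Delta$. An expansion around $s=\infty$ therefore needs about $\sqrt\Delta\log n$ terms to reach $s=1$. We instead start from a value of $s$ of order $\log n$, whatever the degrees.\\

\paragraph{\bf An exact mean-field equation}
Let $r_u=P_{G-u}/P_G$ and let $w_{uv}$ be the edge weights. The mean-field approximation to $r$ is the solution $x$ of $1/x_u=z_u+\sum_vw_{uv}x_v$, which can be found in polynomial time. The true ratios satisfy
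\[\frac1{r_u}=z_u+\sum_vw_{uv}\,\partial_v\log r_u+\sum_vw_{uv}r_v .\]
This is the mean-field equation with $z_u$ shifted by the first sum; it is analogous to the loop equations of random matrix theory. That sum may have $n-1$ terms, but it is a single derivative in a direction of $\ell_\infty$-norm at most $1$. By the Heilmann--Lieb theorem and Cauchy's formula it is $O(1/s)$. Bounds of this kind, from a multivariate zero-free region, were used in \cite{AASV21} to prove spectral independence for the monomers, and in \cite{JMPV23} to show that cumulants are stable under deleting a vertex.\\

\paragraph{\bf An iteration that is stopped early}
We substitute an approximation to $r$ into the shift, solve the mean-field equation, and repeat. Each round uses one derivative of the previous approximation, and we do not claim that the iteration converges. Following the classical proof of the abstract Cauchy--Kovalevskaya theorem \cite{Nir72}, we shrink the complex domain slightly in every round. Over $K$ rounds, each round then multiplies the error by $O(K/s^2)$. Stopping at $K\asymp s^2$ gives error $e^{-\Omega(s^2)}$ in time $n^{O(s^2)}$.\\

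\paragraph{\bf Continuation}
The function $\log r_u$ is holomorphic in the half-plane $\Re s>0$. If it is known to accuracy $e^{-K}$ near a large real point $s_0$, then a conformal map and a Taylor expansion, as in Barvinok's method \cite{Bar16}, determine it at $s=1$ to accuracy about $e^{-\Omega(K/s_0)}$. The iteration allows $K\asymp s_0^2$, so the final error is $e^{-\Omega(s_0)}$, and $s_0\asymp\log(n/\eps)$ is enough.

\subsection{Organization}
\Cref{sec:prelims} contains preliminaries. In \cref{sec:large} we compute the ratios $r_u$ at large monomer weights (\cref{thm:large}). \Cref{sec:continuation} carries out the continuation and proves \cref{thm:main}. We prove \cref{thm:size,thm:perm} in \cref{sec:size,sec:perm}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{\bf Conventions}
Throughout, $n\ge2$. The edge weights form a symmetric matrix with entries $w_{uv}\in[0,1]$, where $w_{uv}=0$ if $uv$ is not an edge, and in particular $w_{uu}=0$. We write $w_u=(w_{uv})_{v\in V}$. The norm $\|\cdot\|$ is always the $\ell_\infty$ norm, and $\partial_e$ is the derivative in the direction $e\in\C^V$. We set
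\[\HH=\{\zeta\in\C:\Re \zeta>0\},\qquad \Omega_a=\{z\in\C^V:\Re z_v>a\text{ for all }v\in V\},\]
and $\log$ denotes the principal branch. Inputs have rational real and imaginary parts, and running times omit a factor polynomial in their bit length.\\

\paragraph{\bf The multivariate matching polynomial}
For $z\in\C^V$, let
\[P_G(z)=\sum_{M}\ \prod_{e\in M}w_e\prod_{v\notin V(M)}z_v,\]
where $M$ ranges over the matchings of $G$. Then $P_G(s\one)=s^nZ_G(s^{-2})$ and $\partial_uP_G=P_{G-u}$. Splitting the sum according to what happens at $u$ gives
\begin{equation}\label{eq:recurrence}
P_G=z_uP_{G-u}+\sum_vw_{uv}P_{G-u-v}.
\end{equation}
Write $r_u=r_u^G=P_{G-u}/P_G$.

\begin{lemma}[Heilmann--Lieb \cite{HL72}]\label{lem:HL}
For $z\in\Omega_0$ we have $P_G(z)\neq0$, $r_u(z)\in\HH$ and $|r_u(z)|\le1/\Re z_u$.
\end{lemma}
\begin{proof}
By induction on the number of vertices, $P_G/P_{G-u}=z_u+\sum_{v\ne u}w_{uv}r_v^{G-u}$ has real part at least $\Re z_u$.
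\end{proof}

Thus
\[y_u(z):=\log r_u(z)\]
is holomorphic on $\Omega_0$, with $|\Im y_u|<\pi/2$. If $v_1,\dots,v_n$ are the vertices and $G_i=G-\{v_1,\dots,v_{i-1}\}$, then
\begin{equation}\label{eq:telescope}
P_G(z)=\exp\Big(-\sum_{i=1}^ny^{G_i}_{v_i}(z)\Big),
\end{equation}
so it suffices to approximate the functions $y_u$ additively. \Cref{lem:HL} also gives $|\frac{d}{ds}\log P_G(s\one)|\le n/\Re s$. Irrational values of $s$ or $\lambda$ that arise below can therefore be rounded, and we do so without comment.

Another consequence of \cref{lem:HL} is that all zeros of $Z_G$ are negative reals. Hence the sequence $(m_k(G))_k$ is log-concave. Also, for $\lambda>0$, the size of a random matching drawn with probability proportional to $\lambda^{|M|}$ is distributed as a sum of independent Bernoulli variables.\\

\paragraph{\bf Derivative estimates}
The following lemma is the reason that no degree enters our bounds.

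\begin{lemma}\label{lem:cauchy}
Let $f:\Omega_a\to\C$ be holomorphic, let $d>0$, $z\in\Omega_{a+d}$ and $\|e\|\le1$.
\begin{enumerate}
\item If $|f|\le A$ on $\Omega_a$, then $|\partial_ef(z)|\le A/d$.
\item If $|\Im f|<\pi/2$ on $\Omega_a$, then $|\partial_ef(z)|\le2/d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $t\mapsto f(z+te)$ is holomorphic on the disc $|t|<d$, so (1) is Cauchy's estimate. In (2), the function $F(t)=\exp f(z+te)$ has positive real part on this disc. Carath\'eodory's inequality gives $|F'(0)|\le2\Re F(0)/d\le 2|F(0)|/d$.
\end{proof}

\paragraph{\bf Taylor coefficients from values}
Let $g(\omega)=\sum_jc_j\omega^j$ be holomorphic near $\{|\omega|\le\rho\}$, and let $\omega_\ell=\rho e^{2\pi i\ell/N}$. For $0\le j<N$,
\begin{equation}\label{eq:dft}
\frac1N\sum_{\ell=1}^Ng(\omega_\ell)\,\omega_\ell^{-j}=c_j+\sum_{p\ge1}c_{j+pN}\,\rho^{pN}.
\end{equation}
An error of $\beta$ in each value $g(\omega_\ell)$ changes the left side by at most $\beta\rho^{-j}$.

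\section{The monomer ratios at large monomer weights}\label{sec:large}

This section proves the estimate on which all of our algorithms are built.

\begin{theorem}\label{thm:large}
Let $K\ge1$ and $a\ge4\sqrt K$ be integers, and let $\theta=4K/a^2\le1/4$. Given $G$ and $z\in\Omega_{2a}$, one can compute every $y_u(z)$ to within $2\theta^K$, deterministically, in time $(n+1)^K\poly(n,K,\log a)$.
\end{theorem}

There are two ingredients: a mean-field map $X$ that is cheap to evaluate, and an exact equation that expresses $y$ through $X$ and the first derivatives of $y$.

\subsection{The mean-field equation}
The equation in the next proposition is the quadratic vector equation of random matrix theory. Existence and uniqueness of its solution, and the contraction argument, are known \cite{HRS07,AEK19}. We include the proof because we need a rate.

\begin{proposition}\label{prop:mean-field}
For every $z\in\Omega_0$ there is a unique $x=x(z)\in\HH^V$ with
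\begin{equation}\label{eq:mean-field}
\frac1{x_u}=z_u+\sum_vw_{uv}x_v\qquad(u\in V).
\end{equation}
The map $X=(\log x_u)_{u\in V}$ is holomorphic on $\Omega_0$, satisfies $|\Im X_u|<\pi/2$, and for every $a>0$,
\begin{equation}\label{eq:lipschitz}
\|X(z)-X(z')\|\le\frac2a\,\|z-z'\|\qquad(z,z'\in\Omega_a).
\end{equation}
For $z\in\Omega_1$, the vector $X(z)$ can be computed to within $2^{-b}$ in time $\poly(n,b)$.
\end{proposition}
\begin{proof}
Suppose that $z\in\Omega_a$ and $\|z\|\le A$. Let $\Psi(x)_u=(z_u+\sum_vw_{uv}x_v)^{-1}$ and
\[\mathcal K=\{x\in\HH^V:\|x\|\le1/a\}.\]
Then $\Psi$ maps the closure of $\HH^V$ into $\mathcal K$, so every solution of \eqref{eq:mean-field} in $\HH^V$ lies in $\mathcal K$. For $\alpha,\alpha'\in\HH$ put
\[\varrho(\alpha,\alpha')=\frac{|\alpha-\alpha'|}{\sqrt{\Re\alpha\,\Re\alpha'}},\]
and note that $\varrho(1/\alpha,1/\alpha')=\varrho(\alpha,\alpha')$. For vectors let $\varrho(x,x')=\max_u\varrho(x_u,x'_u)$.

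Let $x,x'\in\mathcal K$ and fix $u$. The sums $S=\sum_vw_{uv}\Re x_v$ and $S'=\sum_vw_{uv}\Re x'_v$ are at most $n/a$. By Cauchy--Schwarz, $|\sum_vw_{uv}(x_v-x'_v)|\le\varrho(x,x')\sqrt{SS'}$. Therefore
\[\varrho(\Psi(x)_u,\Psi(x')_u)\le\varrho(x,x')\sqrt{\frac{S}{a+S}\cdot\frac{S'}{a+S'}}\le\frac{n}{n+a^2}\,\varrho(x,x').\]
This proves uniqueness.

For existence, let $x^t=\Psi^t(0)$. For $t\ge1$ we have $x^t\in\mathcal K$ and $\Re x^t_u\ge a/(A+n/a)^2$. Since $\|x-x'\|\le\varrho(x,x')/a$ on $\mathcal K$, it follows that
\begin{equation}\label{eq:rate}
\|x^{t+1}-x^t\|\le\frac{2(A+n/a)^2}{a^3}\Big(\frac n{n+a^2}\Big)^{t-1}.
\end{equation}
So the holomorphic maps $z\mapsto x^t$ converge locally uniformly on $\Omega_0$. The limit lies in $\HH^V$ and solves \eqref{eq:mean-field}. The bound \eqref{eq:lipschitz} follows from \cref{lem:cauchy}(2), applied to each $X_u$ on $\Omega_0$, and the convexity of $\Omega_a$.

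Finally, take $a=1$. Since $|x_u|\ge1/(A+n)$, \eqref{eq:rate} shows that $t=O(n(b+\log(A+n)))$ iterations determine $X(z)$ to within $2^{-b-1}$. The map $\Psi$ is $4n$-Lipschitz on $\{x:\Re x_v\ge-1/(2n)\text{ for all }v\}$, so it is enough to carry out the iterations with $O(t\log n)$ bits of precision.
\end{proof}

\subsection{An exact equation for the true ratios}
For a holomorphic map $f=(f_u)_{u\in V}:\Omega_a\to\C^V$, define
\[(Df)_u=\partial_{w_u}f_u=\sum_vw_{uv}\,\partial_vf_u .\]
Since $\|w_u\|\le1$, \cref{lem:cauchy}(2) gives
\begin{equation}\label{eq:Dy}
\|Dy(z)\|\le2/a\qquad(z\in\Omega_a,\ a>0).
\end{equation}

\begin{proposition}\label{prop:exact}
For every $z\in\Omega_2$, we have $y(z)=X\big(z+Dy(z)\big)$.
\end{proposition}
\begin{proof}
For $v\neq u$,
\[\frac{P_{G-u-v}}{P_G}=\frac{\partial_v(r_uP_G)}{P_G}=\partial_vr_u+r_ur_v .\]
Dividing \eqref{eq:recurrence} by $P_{G-u}=r_uP_G$ therefore gives
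\[\frac1{r_u}=z_u+(Dy)_u+\sum_vw_{uv}r_v .\]
By \eqref{eq:Dy} we have $z+Dy(z)\in\Omega_1$, and by \cref{lem:HL} we have $r(z)\in\HH^V$. The uniqueness in \cref{prop:mean-field} shows that $r(z)=x(z+Dy(z))$.
\end{proof}

\subsection{Proof of \texorpdfstring{\cref{thm:large}}{the large weight theorem}}
Let $\eta=\theta^K$. In the algorithm, $D$ is replaced by the difference quotient
\[(D^\eta f)_u(z)=\frac{f_u(z+\eta w_u)-f_u(z)}{\eta}=\int_0^1(Df)_u(z+t\eta w_u)\,dt .\]
The entries of $w_u$ are nonnegative, so the segment in this integral lies in every domain $\Omega_{a'}$ that contains $z$. Hence both bounds of \cref{lem:cauchy} hold for $D^\eta$ as well as for $D$.

Let $d=a/K$ and $a_j=a+jd$, so that $a_0=a\ge4$ and $a_K=2a$. Define $y^{(j)}:\Omega_{a_j}\to\C^V$ for $0\le j\le K$ by
\begin{equation}\label{eq:iteration}
y^{(0)}(z)=X(z),\qquad y^{(j+1)}(z)=X\big(z+D^\eta y^{(j)}(z)\big).
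\end{equation}

\begin{lemma}\label{lem:iteration}
The maps $y^{(j)}$ are well defined and holomorphic, and the argument of $X$ in \eqref{eq:iteration} always lies in $\Omega_{7a/8}$. Moreover, $\|y^{(K)}-y\|\le\theta^K$ on $\Omega_{2a}$.
\end{lemma}
\begin{proof}
Suppose that $y^{(j)}$ is holomorphic on $\Omega_{a_j}$. Its values are values of $X$, so its coordinates have imaginary part less than $\pi/2$ in absolute value. By \cref{lem:cauchy}(2) and $a^2\ge16K$,
\[\|D^\eta y^{(j)}\|\le\frac2d=\frac{2K}a\le\frac a8\qquad\text{on }\Omega_{a_{j+1}}.\]
So $z+D^\eta y^{(j)}(z)\in\Omega_{7a/8}$ for $z\in\Omega_{a_{j+1}}$, and $y^{(j+1)}$ is holomorphic on $\Omega_{a_{j+1}}$. This proves the first assertion by induction.

Let $E_j$ be the supremum of $\|y^{(j)}-y\|$ over $\Omega_{a_j}$. By \eqref{eq:Dy}, the point $z+Dy(z)$ also lies in $\Omega_{7a/8}\subseteq\Omega_{a/2}$ when $z\in\Omega_a$. On $\Omega_{a/2}$, the map $X$ is $(4/a)$-Lipschitz. \Cref{prop:exact} and \eqref{eq:Dy} thus give $E_0\le(4/a)(2/a)\le1/2$.

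Next, $|\partial_{w_u}y_u|\le1$ on $\Omega_2$, so $|\partial_{w_u}^2y_u|\le1/2$ on $\Omega_4$ by \cref{lem:cauchy}(1). Hence $\|D^\eta y-Dy\|\le\eta/4$ on $\Omega_4$. For $z\in\Omega_{a_{j+1}}$, \cref{prop:exact} and \cref{lem:cauchy}(1) now give
\begin{align*}
\|y^{(j+1)}(z)-y(z)\|&\le\frac4a\Big(\|D^\eta(y^{(j)}-y)(z)\|+\|D^\eta y(z)-Dy(z)\|\Big)\\
&\le\frac4a\Big(\frac{E_j}d+\frac\eta4\Big)\le\theta E_j+\frac\eta4 .
\end{align*}
Since $\theta\le1/4$, we conclude that $E_K\le\theta^K/2+\eta/3\le\theta^K$.
\end{proof}

\begin{proof}[Proof of \cref{thm:large}]
We evaluate $y^{(K)}(z)$ by recursion. One evaluation of $y^{(j+1)}$ at a point $z'$ takes one evaluation of $X$ and $n+1$ evaluations of $y^{(j)}$, at the points $z'$ and $z'+\eta w_u$ for $u\in V$. In total, $X$ is evaluated at most $2(n+1)^K$ times.

Compute each value of $X$ to within $\beta_0=(\eta/3)^{K+1}$, which requires $O(K^2\log a)$ bits. We claim that the computed values of $y^{(j)}$ have error at most $\beta_j=(3/\eta)^j\beta_0$. Suppose this holds for some $j<K$. The computed argument of $X$ at the next level then has error at most $2\beta_j/\eta\le1$. Since $7a/8-1\ge a/2$, it lies in $\Omega_{a/2}$, where \cref{prop:mean-field} applies and $X$ is $1$-Lipschitz. The new error is at most $2\beta_j/\eta+\beta_0\le\beta_{j+1}$, which proves the claim.

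The output is thus within $\beta_K=\eta/3$ of $y^{(K)}(z)$, and within $2\theta^K$ of $y(z)$ by \cref{lem:iteration}.
\end{proof}

\section{Continuation to the half-plane: Proof of \texorpdfstring{\cref{thm:main}}{the main theorem}}\label{sec:continuation}

We now pass from large monomer weights to arbitrary ones.

\begin{proposition}\label{prop:continuation}
Let $\tau,\eps\in(0,1]$, and let $s\in\C$ satisfy $\Re s\ge\tau$ and $|s|\le2$. For any vertex $u$, one can compute $y_u(s\one)$ to within $\eps$, deterministically, in time $n^{O(\tau^{-2}\log^2(2/(\tau\eps)))}$.
\end{proposition}
\begin{proof}
Let $C$ be a large absolute constant, and set
\[k=\lceil C\tau^{-1}\log(2/(\tau\eps))\rceil,\qquad K=k^2,\qquad s_0=20k .\]
The function
\[g(\omega)=y_u\Big(s_0\,\frac{1+\omega}{1-\omega}\,\one\Big)=\sum_{j\ge0}c_j\omega^j\]
is holomorphic on the unit disc, and $|\Im g|<\pi/2$. For $j\ge1$ and $0<\rho<1$,
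\[c_j\rho^j=\frac i\pi\int_0^{2\pi}\Im g(\rho e^{i\phi})\,e^{-ij\phi}\,d\phi ,\]
so $|c_j|\le\pi$.

We first compute $c_0,\dots,c_{K-1}$. If $|\omega|=1/3$, then $s_0(1+\omega)/(1-\omega)$ has real part at least $10k$. Round this number to within $4^{-K}$. Its real part still exceeds $8k$, and by \cref{lem:cauchy}(2) the value of $y_u$ changes by at most $4^{-K}$. \Cref{thm:large} with $a=4k$ and $\theta=1/4$ then computes $g(\omega)$ to within $3\cdot4^{-K}$, in time $n^{O(K)}$. Applying \eqref{eq:dft} with $\rho=1/3$ and $N=K$, we obtain numbers $\widehat c_j$ with
\[\sum_{j<K}|\widehat c_j-c_j|\le\sum_{j<K}\big(3^{j+1}4^{-K}+5\cdot3^{-K}\big)\le7\,(3/4)^K .\]

The value we want is $g(\omega_*)$, where $\omega_*=(s-s_0)/(s+s_0)$. Since $s_0\ge20$,
\[1-|\omega_*|^2=\frac{4s_0\Re s}{|s+s_0|^2}\ge\frac{4s_0\tau}{(s_0+2)^2}\ge\frac{2\tau}{s_0},\]
and so $|\omega_*|\le1-\tau/s_0$. Therefore
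\[\Big|g(\omega_*)-\sum_{j<K}\widehat c_j\,\omega_*^j\Big|\le7\,(3/4)^K+\frac{\pi|\omega_*|^K}{1-|\omega_*|}\le7\,(3/4)^K+\frac{80k}\tau\,e^{-\tau k/20}.\]
This is at most $\eps/2$ if $C$ is large enough. Carrying out the arithmetic in this proof with $O(K)$ bits of precision adds at most $\eps/2$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Let $\kappa=\kappa(\lambda)\ge1$. If $\kappa\ge n$, we can list all matchings, of which there are at most $n^n$, within the stated time. So assume that $\kappa<n$.

If $|\lambda|<1/2$, multiply $\lambda$ by a power of $2$ to bring $|\lambda|$ into $[1/2,1)$, and divide the edge weights by the same power. This does not change $Z_G(\lambda)$. Now let $s=\lambda^{-1/2}\in\HH$. Then $|s|\le\sqrt2$ and
\[\Re s=|\lambda|^{-1/2}\cos(\tfrac12\arg\lambda)\ge\kappa^{-1/2}.\]
Apply \cref{prop:continuation}, with $\tau=\kappa^{-1/2}$ and error $\eps/(2n)$, to each of the $n$ terms in \eqref{eq:telescope} at $z=s\one$. This gives an $\eps$-approximation of $Z_G(\lambda)=s^{-n}P_G(s\one)$. As $\tau\ge n^{-1/2}$, the running time is $n^{O(\kappa\log^2(n/\eps))}$.
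\end{proof}

\section{Matchings of a given size: Proof of \texorpdfstring{\cref{thm:size}}{the fixed size theorem}}\label{sec:size}

Graphs in this section are unweighted. For $\lambda>0$, let $\P_\lambda$ be the law of a matching $M$ drawn with probability $\lambda^{|M|}/Z_G(\lambda)$. Then
\begin{equation}\label{eq:size}
m_k(G)=\P_\lambda(|M|=k)\,Z_G(\lambda)\,\lambda^{-k}.
\end{equation}
As in \cite{JPSS22}, we choose $\lambda$ so that $k$ is a likely size, and we compute its probability by Fourier inversion. Without a degree bound, the variance of $|M|$ can be small even when $k$ is large, and this case needs a separate argument. We may assume that $\delta\ge1/n$, since otherwise we can list all matchings. Let $\Lambda=1/(4\delta)$.

\subsection{Choosing the activity}

\begin{lemma}\label{lem:activity}
In time $n^{O(\Lambda\log^2n)}$ one can find $\lambda\in[n^{-2},2\Lambda]$ with $\P_\lambda(|M|=k)\ge1/(4n)$.
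\end{lemma}
\begin{proof}
Let $\mu(\lambda)=\E_\lambda|M|$. For an edge $e$, the probability that both of its endpoints are unmatched is $\P_\lambda(e\in M)/\lambda$. In particular $\P_\lambda(e\in M)\le\lambda$, and $\mu(n^{-2})<1$.

Fix a maximum matching $M^*$. The expected number of edges of $M^*$ with both endpoints unmatched is at most $\mu(\lambda)/\lambda$. Every other edge of $M^*$ meets an edge of $M$, and each edge of $M$ meets at most two edges of $M^*$. Hence $m^*(G)\le\mu(\lambda)/\lambda+2\mu(\lambda)$, which gives
\[\mu(\Lambda)\ge\frac{\Lambda}{2\Lambda+1}\,m^*(G)\ge(1/2-\delta)\,m^*(G)\ge k .\]
So $\mu(\lambda_*)=k$ for some $\lambda_*\in[n^{-2},\Lambda]$.

If a sum of independent Bernoulli variables has an integer mean, then that integer is a most likely value \cite{Dar64}. Thus $\P_{\lambda_*}(|M|=k)\ge1/n$. The derivative of $\log\P_\lambda(|M|=k)$ with respect to $\log\lambda$ is $k-\mu(\lambda)\in[-n/2,n/2]$. A geometric grid in $[n^{-2},2\Lambda]$ with ratio $1+1/n$ therefore contains a point where this probability is at least $e^{-1/2}/n$. By \eqref{eq:size}, the probability is proportional to $\lambda^k/Z_G(\lambda)$. We compute a $0.1$-approximation of this quantity at every grid point by \cref{thm:main}, and we return a point where the approximation has the largest modulus.
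\end{proof}

\subsection{Computing the probability}

\begin{proof}[Proof of \cref{thm:size}]
Take $\lambda$ from \cref{lem:activity}, and put
\[p=\P_\lambda(|M|=k),\qquad\gamma=\eps/(100n),\qquad L=\log(2/\gamma).\]
By \eqref{eq:size} and \cref{thm:main}, it suffices to compute $p$ to within $3\gamma$. Consider the entire function
\[g(\zeta)=\E_\lambda e^{\zeta(|M|-k)}=e^{-k\zeta}\,\frac{Z_G(\lambda e^\zeta)}{Z_G(\lambda)} .\]
For $|\zeta|\le2$ we have $\kappa(\lambda e^\zeta)=O(\Lambda)$. So for any constant $C$, \cref{thm:main} gives an $e^{-CL}$-approximation of $g(\zeta)$ at such a point in time $n^{O(\Lambda L^2)}$.

Write $|M|$ as a sum of independent Bernoulli variables with means $p_j$, and let $\mu$ and $\sigma^2=\sum_jp_j(1-p_j)$ be its mean and variance. For real $\phi$,
\begin{equation}\label{eq:char}
|g(i\phi)|^2=\prod_j\big(1-2p_j(1-p_j)(1-\cos\phi)\big),
\end{equation}
which is nonincreasing in $|\phi|$ on $[0,\pi]$. From a $0.1$-approximation of $g(i\pi/2)$, we can name one of the following two cases that holds.

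\emph{Case 1: $|g(i\pi/2)|\le2\gamma$.} The probability $p$ is the average of $g(i\phi)$ over the $n+1$ multiples $\phi$ of $2\pi/(n+1)$ in $(-\pi,\pi]$. By \eqref{eq:char}, dropping the terms with $|\phi|>\pi/2$ changes the average by at most $2\gamma$. The remaining terms have modulus at most $1$, and we compute each to within $\gamma$.

\emph{Case 2: $|g(i\pi/2)|\ge\gamma/2$.} By \eqref{eq:char} we have $|g(i\pi/2)|\le e^{-\sigma^2}$, so $\sigma^2\le L$. Bennett's bound states that for real $t$,
\[\E_\lambda e^{t(|M|-\mu)}\le\exp\big(\sigma^2(e^{|t|}-1-|t|)\big).\]
Taking $t=\pm1$ gives $1/(4n)\le p\le\exp(\sigma^2-|k-\mu|)$, so $|k-\mu|\le2L$. Taking $|t|\le8$ then gives $|g(\zeta)|\le e^{C_1L}$ for $|\zeta|\le8$, where $C_1$ is an absolute constant. The Taylor coefficients of $g$ at $0$ thus satisfy $|c_j|\le e^{C_1L}8^{-j}$, and
\[p=\frac1{2\pi}\int_{-\pi}^\pi g(i\phi)\,d\phi=\sum_{j\ge0}b_jc_j,\qquad b_j=\frac1{2\pi}\int_{-\pi}^\pi(i\phi)^j\,d\phi,\quad|b_j|\le\pi^j .\]
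Apply \eqref{eq:dft} with $\rho=1$, using $N$ values of $g$ computed to within $\beta$. The resulting numbers $\widehat c_j$ satisfy
\[\Big|p-\sum_{j<N}b_j\widehat c_j\Big|\le\pi^N\beta+4e^{C_1L}(\pi/8)^N .\]
This is at most $\gamma$ for $N=\lceil C_2L\rceil$ and $\beta=e^{-C_3L}$, with suitable absolute constants $C_2,C_3$. Absolute error $\beta$ is achieved by an $e^{-O(L)}$-approximation, since $|g|\le e^{C_1L}$ on the unit circle.
\end{proof}

\subsection{Beyond half the matching number}
The algorithm of \cite{JS89} counts the perfect matchings of a graph $H$ on $2h$ vertices in polynomial time whenever $m_{h-1}(H)/m_h(H)$ is polynomially bounded. The next proposition shows that replacing $1/2-\delta$ by $1/2+\delta$ in \cref{thm:size} would derandomize that result too, in quasi-polynomial time.

\begin{proposition}\label{prop:threshold}
Fix $\delta\in(0,1/2)$. Let $H$ be a graph on $2h$ vertices with $m_{h-1}(H)\le R\,m_h(H)$, and let $\eps\in(0,1)$. In time $\poly(h,R,1/\eps)$ one can construct a graph $G$, an integer $k\le(1/2+\delta)m^*(G)$ and an integer $Q>0$ such that
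\[m_h(H)\le m_k(G)/Q\le(1+\eps)\,m_h(H).\]
\end{proposition}
\begin{proof}
We may assume that $H$ has a perfect matching, since this can be tested in polynomial time and the other case is trivial. Let $t=\lceil\max\{(h+1)/\delta,\ 2R/(\delta^2\eps)\}\rceil$. Let $F$ be $K_{t,t}$ with a pendant edge added at each vertex, so that $m^*(F)=2t$. Let $G$ be the disjoint union of $H$ and $F$, and set
\[\ell=\lceil(1+\delta)t\rceil,\qquad k=\ell+h,\qquad Q=m_\ell(F)=\sum_j\binom tj^2j!\binom{2t-2j}{\ell-j}.\]
Then $k\le(1+2\delta)t\le(1/2+\delta)m^*(G)$.

Consider a matching of $F$ of size $i>\ell$. At most $t$ of its edges meet the right side of $K_{t,t}$, so it has at least $\delta t$ pendant edges on the left. In the same way it has at least $\delta t$ on the right. Replacing one pendant edge on each side by the edge of $K_{t,t}$ between them gives a matching of size $i-1$. Each matching arises in this way at most $t$ times, so $m_i(F)\le m_{i-1}(F)/(\delta^2t)$. By log-concavity, $m_{h-j}(H)\le R^jm_h(H)$. Hence
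\[Q\,m_h(H)\le m_k(G)=\sum_{j\ge0}m_{h-j}(H)\,m_{\ell+j}(F)\le Q\,m_h(H)\sum_{j\ge0}\Big(\frac R{\delta^2t}\Big)^j\le(1+\eps)\,Q\,m_h(H).\qedhere\]
\end{proof}

\section{Permanents and hafnians: Proof of \texorpdfstring{\cref{thm:perm}}{the permanent theorem}}\label{sec:perm}

Let $S$ be $\per B$ or $\haf B$. Let $G$ be $K_{n,n}$ in the first case and $K_{2n}$ in the second, with edge weights $w_e=B_e-\delta\in[0,1]$. In each perfect matching, expand the product of the factors $w_e+\delta$. This gives $S=\sum_{j=0}^nT_j$, where
\[T_j=j!\,\delta^j\,m_{n-j}(G)\quad\text{for the permanent},\qquad T_j=(2j-1)!!\,\delta^j\,m_{n-j}(G)\quad\text{for the hafnian}.\]
Put $(\alpha,\beta)=(1,1)$ in the first case and $(\alpha,\beta)=(1/2,2)$ in the second. In both cases $T_j=m_{n-j}(G)(\beta\delta)^j\,\Gamma(j+\alpha)/\Gamma(\alpha)$, and therefore
\begin{equation}\label{eq:integral}
S=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}e^{-t}\,P_G\big(\sqrt{\beta\delta t}\,\one\big)\,dt .
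\end{equation}
Small values of $t$, which correspond to large activities, contribute little to this integral.

\begin{lemma}\label{lem:truncate}
Let $t_0=\delta n/8$ and $t_1=2n+2+2\log(10/\eps)$. The part of the integral \eqref{eq:integral} outside $[t_0,t_1]$ is at most $(e^{-\delta n/8}+\eps/10)\,S$.
\end{lemma}
\begin{proof}
Let $J$ be a random variable with $\P(J=j)=T_j/S$. Given $J$, let $Y$ have the Gamma distribution with shape $J+\alpha$ and scale $1$. The right side of \eqref{eq:integral}, divided by $S$, is the integral of the density of $Y$.

A matching of size $n-j-1$ extends to one of size $n-j$ in at most $(j+1)^2$ ways in $K_{n,n}$, and in at most $(j+1)(2j+1)$ ways in $K_{2n}$. A matching of size $n-j$ contains $n-j$ matchings of size $n-j-1$. Since the edge weights are at most $1$, in both cases
\[(j+1)\,T_{j+1}\ge\delta\,(n-j)\,T_j .\]
So $T_j/(\binom nj\delta^j)$ is nondecreasing in $j$, and $J$ stochastically dominates the binomial distribution with parameters $n$ and $\delta/(1+\delta)\ge\delta/2$. By Markov's inequality,
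\[\P(Y\le t_0)\le e^{t_0}\,\E e^{-Y}\le e^{t_0}\,\E\,2^{-J}\le e^{t_0}(1-\delta/4)^n\le e^{-\delta n/8}.\]
Similarly, $\P(Y\ge t_1)\le e^{-t_1/2}\,\E e^{Y/2}\le e^{-t_1/2}\,2^{n+1}\le\eps/10$.
\end{proof}

\begin{proof}[Proof of \cref{thm:perm}]
If $e^{-\delta n/8}>\eps/10$, then $\log^2(n/\eps)/(\delta^2n)=\Omega(n)$, and we can compute $S$ from its definition within the first time bound. Otherwise, by \cref{lem:truncate}, restricting \eqref{eq:integral} to $[t_0,t_1]$ loses at most a fraction $\eps/5$ of $S$.

In the variable $\log t$, the integrand is $t^\alpha e^{-t}$ times a polynomial in $t$ of degree $n$ with nonnegative coefficients. Its logarithmic derivative on the restricted range is at most $n+1+t_1$ in absolute value. A Riemann sum with $\poly(n/\eps)$ points therefore has relative error at most $\eps/10$. It remains to find an $(\eps/10)$-approximation of $P_G(s\one)$ at each of these points, where
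\[s=\sqrt{\beta\delta t}\ge\sqrt{\delta^2n/8}.\]
The corresponding activity $s^{-2}$ is at most $8/(\delta^2n)$, so \cref{thm:main} gives the first time bound.

Now suppose that $\delta\ge n^{-1/2+c}$ and $\eps\ge\exp(-n^{c/2})$. We may assume that $n$ is large in terms of $c$. Then $e^{-\delta n/8}\le\eps/10$ and $s\ge n^c/3$, and no continuation is needed. Apply \cref{thm:large} to the $2n$ terms of \eqref{eq:telescope}, with
\[a=\lfloor n^c/10\rfloor,\qquad K=\Big\lceil\frac{\log(100n/\eps)}{c\log n}\Big\rceil .\]
We have $s>2a$ and $K=O_c(n^{c/2})$, so $\theta=4K/a^2\le n^{-c}\le1/4$. Each term has error at most $2\theta^K\le\eps/(50n)$, and the running time is $(2n+1)^K\poly(n/\eps)=(n/\eps)^{O(1/c)}$.
\end{proof}

\end{document}
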